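\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\numberwithin{equation}{section}

\title[Compactness for the fractional Yamabe problem]{Compactness for the fractional Yamabe problem on Poincar\'e--Einstein manifolds up to dimension 23}
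\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The extension problem on a Poincar\'e--Einstein manifold defines conformally covariant operators of order $2\gamma\in(0,2)$ on its boundary. We prove that the solutions of the associated Yamabe equation form a compact set whenever the boundary has dimension at most $23$, with hyperbolic space as the only exception. For locally conformally flat boundaries this holds in every dimension. The main step uses the action of the conformal group on tensor fields to write the Pohozaev quadratic form as an explicit series, whose sign is then determined with Wilson polynomials.
\end{abstract}

\maketitle

\section*{Introduction}

The equation by which Caffarelli--Silvestre~\cite{CS07} realize the fractional Laplacian as a Dirichlet-to-Neumann map is the eigenvalue equation of hyperbolic space. This can be exploited in two ways. Frahm--{\O}rsted--Zhang~\cite{FOZ19} use the symmetry: they solve the extension problem for differential forms by means of representations of the conformal group. Chang--Gonz\'alez~\cite{CG11} give up the symmetry, replace hyperbolic space by a Poincar\'e--Einstein manifold, and recover the scattering operators of Graham--Zworski~\cite{GZ03}.

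The central nonlinear question about the curved operators is the fractional Yamabe problem of Gonz\'alez--Qing~\cite{GQ13}. Much is known about the existence of solutions (see e.g.\ \cite{KMW18,MN17,WZ21}), and little about the set of all solutions. We show that the representation theoretic method gives a priori estimates for this set. Our operators act on functions, which is form degree zero in \cite{FOZ19}. The relevant representation, however, lives on tensor fields, namely on the perturbations of the metric.

\subsection*{The compactness theorem}

Let $(X^{n+1},g)$, $n\geq2$, be a connected conformally compact manifold with $\Ric=-ng$ and smooth conformal infinity $(M,[h])$. Throughout,
$$ 0<\gamma<1,\qquad \sigma=\frac n2-\gamma,\qquad \lambda=\sigma(n-\sigma),\qquad q=\frac{n+2\gamma}{n-2\gamma}. $$
As usual we assume that the spectrum of $-\Delta_g$ lies above $\lambda$. Let $P$ be the fractional conformal Laplacian of order $2\gamma$. We assume $P>0$, which means that the fractional Yamabe constant is positive. The conformal metrics of constant fractional curvature then correspond, up to scaling, to the solutions of
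\begin{equation}\label{eq:Yamabe}
 Pf=f^q,\qquad 0<f\in C^\infty(M).
\end{equation}

\begin{thmalph}[{see Section~\ref{sec:Blowup}}]\label{thm:A}
Assume that $X$ is not isometric to $\HH^{n+1}$ and that one of the following holds:
\begin{enumerate}
\item $n\leq23$;
\item $M$ is locally conformally flat;
\item the Weyl tensor of $M$ and its covariant derivative have no common zero.
\end{enumerate}
Then the set of solutions of \eqref{eq:Yamabe} is compact in $C^\infty(M)$.
\end{thmalph}

For the classical Yamabe equation, compactness was conjectured by Schoen, who proved it in the locally conformally flat case. After work in low dimensions by several authors (see \cite{Mar05,LZ07} and the references there), Khuri--Marques--Schoen~\cite{KMS09} established it for $n\leq24$. It fails for $n\geq25$ by Brendle~\cite{Bre08} and Brendle--Marques~\cite{BM09}.

For general $\gamma\in(0,1)$, the closest result is due to Kim--Musso--Wei~\cite{KMW21}. It requires the second fundamental form of the boundary to vanish nowhere, so it applies to no Poincar\'e--Einstein manifold. For $\gamma=\frac12$, equation \eqref{eq:Yamabe} is a boundary Yamabe problem, and conformally flat or low-dimensional $X$ are treated in \cite{FOA03,KMW21b}. In the other direction, Kim--Musso--Wei~\cite{KMW17} construct asymptotically hyperbolic manifolds with noncompact solution sets for $n\geq25$, and for $n=24$ unless $\gamma$ is close to $1$. Thus Theorem~\ref{thm:A} covers every dimension below these examples. They are not required to be Einstein, and we do not prove that $23$ is optimal among Einstein metrics.

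\subsection*{The Pohozaev form}

In conformal normal coordinates $h=\exp(k)$, and the Taylor coefficients $k_j$ of $k$ lie in the spaces
$$ V_j=\{k:\RR^n\to{\rm Sym}^2\RR^n\text{ homogeneous polynomial of degree }j:\ \tr k=0,\ k(y)y=0\}. $$
Let $F(k)$ be the second variation of the Yamabe functional of the sphere, with the sign that makes it nonnegative (see Section~\ref{sec:Variation}). It is finite on polynomials of degree less than $\sigma$. Concentration of solutions is governed by the \emph{Pohozaev form}
$$ \calQ(k)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=1}F\Big(\sum_j\varepsilon^jk_j\Big),\qquad k=\sum_jk_j\in V_{<\sigma}:=\bigoplus_{2\leq j<\sigma}V_j. $$
We compute it in all dimensions. Note that $V_{<\sigma}=0$ for $n\leq4$.

\begin{thmalph}[{see Section~\ref{sec:Variation}}]\label{thm:B}
Let $n\geq5$. The ${\rm O}(n)$-types in $V_{<\sigma}$ have highest weights $(m,e)$ with $m\geq2$ and $e\in\{0,1,2\}$. The multiplicity space of $(m,e)$ embeds into the even polynomials $Y$ of degree less than $\sigma-(m+2-e)$, in such a way that $\calQ$ becomes a positive multiple of
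\begin{equation}\label{eq:Series}
 \sum_{\ell\geq m}\Omega_\ell\,Y\big(\ell+\tfrac{n-1}2\big)Y\big(\ell+\tfrac{n+1}2\big),\qquad
 \Omega_\ell=\frac{\rho_\ell\,\ell!}{(\ell+n-1)!}\prod_{i=e-2}^{m-1}(\ell-i)(\ell+n+i).
\end{equation}
The weights depend on $\gamma$ only through the numbers $\rho_\ell$ of \eqref{eq:rho}, which satisfy
\begin{equation}\label{eq:rhoBounds}
 \frac1{1+\kappa\,\ell(\ell+n)}\leq\rho_\ell\leq1,\qquad \kappa=\frac{8(n-1)}{3(n+2)(n-2)^3}.
\end{equation}
\end{thmalph}

The weights are positive, so negative terms occur only where $Y$ changes sign. They can prevail only if the weights are concentrated on a few values of $\ell$, and this happens for large $n$.

\begin{thmalph}[{see Section~\ref{sec:Positivity}}]\label{thm:C}
For $n\leq23$ and all $\gamma\in(0,1)$ the form $\calQ$ is positive definite on $V_{<\sigma}$.
\end{thmalph}

\subsection*{Methods}

The outline is that of \cite{KMS09}: a Pohozaev identity forces the metric to be flat to high order at a blow-up point, and the sign of a mass then gives a contradiction. As in Jin--Li--Xiong~\cite{JLX17} we work with an integral equation. We only need to analyze the highest bubble.

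The sign of the mass was conjectured for locally conformally flat boundaries in \cite{KMW18} (see also \cite{ALW26}). We need it when the metric is flat only to finite order, and include a proof. It rests on a gradient comparison in the spirit of Kr\"oger~\cite{Kro92} and on a Bochner identity of the kind used by Case--Chang~\cite{CC16} for the scalar curvature of their adapted metric.

The group ${\rm O}(1,n+1)$ acts unitarily on perturbations of the round conformal structure modulo trivial ones. M{\o}ller--{\O}rsted~\cite{MO14} used this representation to study Hessians of conformal functionals. Our form $F$ is invariant only under ${\rm O}(n+1)$, and $\calQ$ is its derivative along a dilation. This leads to \eqref{eq:Series}.

\subsection*{Structure of the paper}

Section~\ref{sec:Green} describes the Green function near the diagonal, and Section~\ref{sec:Mass} determines the sign of its constant term. Theorems~\ref{thm:B}, \ref{thm:C} and \ref{thm:A} are proved, in this order, in Sections~\ref{sec:Variation}, \ref{sec:Positivity} and \ref{sec:Blowup}. Appendix~\ref{sec:Wilson} contains the computation with Wilson polynomials.

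\section{The Poisson transform and the Green function}\label{sec:Green}

In this section we collect the linear theory.

\subsection{The extension problem}

A representative $h$ determines a defining function $x$ with $g=x^{-2}(dx^2+h_x)$ near $M$. The family $h_x=h+O(x^2)$ is polyhomogeneous \cite{CDLS05}. Its terms of order less than $n$ are even in $x$ and are universal local expressions in $h$. Logarithms occur only for even $n\geq4$, starting at order $n$.

\begin{fact}[{see \cite{JSB00,GZ03}}]\label{fct:Scattering}
For $f\in C^\infty(M)$ the equation $(\Delta_g+\lambda)u=0$ has a unique solution
$$ u=\calP f=x^\sigma\big(f+d_\gamma^{-1}x^{2\gamma}Pf+O(x^2)\big),\qquad d_\gamma=4^\gamma\,\Gamma(\gamma)/\Gamma(-\gamma)<0. $$
The expansion may be differentiated by $x\partial_x$ and along $M$. Moreover:
\begin{enumerate}
\item With $d$ the distance on $M$, the kernel of $\calP$ is positive and $O\big((x/(x^2+d^2))^{n-\sigma}\big)$. As $x+d\to0$ it is asymptotic to the Poisson kernel of the half space.
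\item $P$ is a conformally covariant self-adjoint pseudodifferential operator with principal symbol $|\xi|^{2\gamma}$. For $j<n$ the term of degree $2\gamma-j$ of its symbol is a universal expression in $h$ involving $j$ derivatives in total.
\end{enumerate}
\end{fact}

The references treat smooth $h_x$. We recall the symbol construction, which exhibits the universality and is not disturbed by logarithms. One seeks $x^{-\sigma}\calP$ as an operator with symbol $\sum_jb_j(x,y,\xi)$, where $b_j$ has degree $-j$ under $(x,\xi)\mapsto(x/t,t\xi)$. Each $b_j$ is the decaying solution of
$$ \big(\partial_x^2+(1-2\gamma)x^{-1}\partial_x-|\xi|_h^2\big)b_j=F_j,\qquad b_j|_{x=0}=\delta_{j0}, $$
where $F_j$ is built from $b_0,\dots,b_{j-1}$ and the terms of order at most $j$ of $h_x$. Logarithms therefore enter only for $j\geq n$. The final error is smoothing and $O(x^{\sigma+2})$. It is removed by the resolvent (see \cite{AC96} for boundary regularity with polyhomogeneous coefficients). Every step can be differentiated with respect to parameters.

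\subsection{Conformal normal coordinates}

Let $G$ be the multiple of the kernel of $P^{-1}$ with $G\sim d^{-2\sigma}$ at the diagonal. It is positive \cite[Proposition~1.5]{KMW18}. By Fact~\ref{fct:Scattering} we have
\begin{equation}\label{eq:GBounds}
 G\asymp d^{-2\sigma},\qquad |\partial_yG|\lesssim G/d,\qquad |(\partial_y+\partial_{y'})G|\lesssim G\quad\text{in any chart.}
\end{equation}

We call $h$ \emph{normal at $p$} if, in coordinates centered at $p$, it equals $\exp(k)$ with $\tr k=0$ and with Taylor coefficients $k_0=k_1=0$ and $k_j\in V_j$ for $j\leq n$. The volume element is then $dy$. Such metrics and coordinates are obtained from \cite[Theorem~5.1]{LP87} after dividing the metric by $(\det h)^{1/n}$. They can be chosen in a bounded subset of $C^\infty$ as $p$ varies, with conformal factor $1$ at $p$. If $M$ is locally conformally flat we take $k=0$.

The only ${\rm O}(n)$-invariant tensors of degree $j$ are combinations of $|y|^j\,{\rm id}$ and $|y|^{j-2}y\otimes y$. None of them except $0$ lies in $V_j$. Hence
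\begin{equation}\label{eq:NoInvariants}
 \text{every ${\rm O}(n)$-invariant linear functional on $V_j$ vanishes.}
\end{equation}
We give $k_j$ weight $j$, write $K=|y-y'|^{-2\sigma}$ and $\varrho=|y|+|y'|$, and fix a number $a$ with
$$ 2\sigma<2a<\min\{\lfloor2\sigma\rfloor+1,\,n,\,4\sigma\}. $$

\begin{lemma}\label{lem:Expansion}
If $h$ is normal at $p$, then near $(p,p)$
\begin{equation}\label{eq:Expansion}
 G=K+\sum_{2\leq m\leq2\sigma}K_m-\Lambda\log|y-y'|+A+E,\qquad |E|+|(y\partial_y+y'\partial_{y'})E|\lesssim\varrho^{2a}K.
\end{equation}
Here $A$ and $\Lambda$ are constants, and $K_m=O(\varrho^mK)$ is homogeneous of degree $m-2\sigma$ in $(y,y')$. The terms $K_m$ and $\Lambda$ are universal ${\rm O}(n)$-equivariant polynomials in the $k_j$, of weight $m$ and $2\sigma$ respectively. The estimates are uniform for bounded families of normal metrics.
\end{lemma}

\begin{proof}
For $j\leq2\sigma$ the term of degree $-2\gamma-j$ in the symbol of $P^{-1}$ is universal. Expand it in $y$ up to order $\lfloor2\sigma\rfloor-j$ and take the Fourier transform in $\xi$. This gives kernels of degree $j-2\sigma$ in $y-y'$, and a logarithm if $j=2\sigma$. Collecting them by weight gives $K_m$ and $\Lambda$. The Taylor remainders satisfy the bound for $E$.

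What is left is an operator of order less than $-n-(2a-2\sigma)$. Its kernel is H\"older continuous with exponent $2a-2\sigma$. The derivatives $\partial_y+\partial_{y'}$ of this kernel are bounded, and its derivatives $\partial_y$ are $O(|y-y'|^{2a-2\sigma-1})$. Let $A$ be its value at $(0,0)$.
\end{proof}

\section{The sign of the constant term}\label{sec:Mass}

In this section we prove the following statement.

\begin{proposition}\label{prop:Mass}
Let $X\neq\HH^{n+1}$, and let $h$ be normal at $p$ with $k_j=0$ for all $j\leq\sigma$. Then $A>0$.
\end{proposition}

Put $u=\calP G(p,\cdot)>0$, $v=u^{1/\sigma}$ and $W=1-|\nabla\log v|_g^2$.

\subsection{A gradient estimate}

\begin{lemma}\label{lem:Gradient}
We have $W\geq0$. In particular $x\lesssim v\lesssim x^{-1}$ near $M$.
\end{lemma}

\begin{proof}
Approximate $\delta_p$ by positive smooth functions. It then suffices to prove $|\nabla\log u|\leq\sigma$ for $u=\calP f$ with $f$ and $Pf$ smooth and positive. Put $\phi=\log u$ and $\tau=|\nabla\phi|$. Since $d_\gamma<0$, we have $\tau<\sigma$ near $M$.

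Suppose that $\max\tau>\sigma$, and let $\nu=\nabla\phi/\tau$ where $\tau>0$. We have $\Delta\phi=-\lambda-\tau^2$ and $|\nabla^2\phi|^2\geq|\nabla\tau|^2+(\Delta\phi-\partial_\nu\tau)^2/n$. Bochner's formula gives
$$ \tau\Delta\tau\geq\tfrac1n(\lambda+\tau^2+\partial_\nu\tau)^2-2\tau^2\partial_\nu\tau-n\tau^2. $$
With $N=(\tau-\sigma)(n-\sigma-\tau)=n\tau-\tau^2-\lambda$ it follows that
$$ \Delta\tau\geq2(\partial_\nu\tau-N)-2\tau\,\partial_\nu\tau. $$
Thus $N\geq0$ at the maximum of $\tau$, so $\tau\leq n-\sigma$. By the strong maximum principle $\tau<n-\sigma$.

Choose $1<\theta<1/\gamma$ and a function $\Psi$ on $(\sigma,n-\sigma)$ with $\Psi'=\tau/N$. As $\Psi(\sigma+)=-\infty$, the function $\Psi(\tau)-\theta\phi$ attains a maximum on $\{\tau>\sigma\}$. There $\nabla\tau=\theta N\nu$, and so
$$ 0\geq\Delta\big(\Psi(\tau)-\theta\phi\big)\geq(\theta-1)\big(2\tau+\theta(\tau^2-\lambda)\big)>2\sigma(\theta-1)(1-\theta\gamma). $$
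This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:Hopf}
If $X\neq\HH^{n+1}$, then $W\gtrsim x^{\sigma+1}v^{1-\sigma}$ near $M$.
\end{lemma}

\begin{proof}
Let $\zeta=v^{\sigma-1}W$ and $\mathcal L=\Delta+(\sigma+1)(n-\sigma-1)$, and let $B$ be the trace-free part of $v\nabla^2(1/v)$. We have $\Delta\log v=\sigma W-n$, and Bochner's formula for $\log v$ becomes
$$ \mathcal L\zeta=-2v^{\sigma-1}|B|^2+\frac{(\sigma+1)(2\gamma-1)}{n+1}\,v^{1-\sigma}\zeta^2. $$
By the strong maximum principle, either $\zeta>0$ or $\zeta\equiv0$.

If $\zeta\equiv0$, then $\nabla^2(1/v)=g/v$ and $|\nabla\log v|=1$. Hence $g=ds^2+e^{2s}g_0$ on $\RR\times X_0$ with $X_0$ complete. Since $X$ has bounded curvature and positive injectivity radius, letting $s\to-\infty$ shows that $X_0$ is flat $\RR^n$. So $X=\HH^{n+1}$, which is excluded.

Thus $\zeta>0$. Fix $0<\beta<\min\{2,2\sigma\}$ and put $\psi=x^{\sigma+1}(1+x^\beta)$. On a thin collar $\{x\leq x_0\}$ we have $\mathcal L\psi\gtrsim x^{\sigma+1+\beta}$ and $\mathcal Lx^{n/2}<0$. Take $c>0$ so small that $c\psi<\zeta$ on $\{x=x_0\}$. If $x^{-n/2}(c\psi-\zeta)$ were positive somewhere in the collar, it would have a positive interior maximum, because $\sigma+1>\frac n2$. At that point $\mathcal L(c\psi-\zeta)<0$. But there $v^{1-\sigma}\zeta^2\lesssim c^2x^{\sigma+1+\beta}$ by Lemma~\ref{lem:Gradient}, so $\mathcal L(c\psi-\zeta)>0$ if $c$ is small. Hence $\zeta\geq c\psi$.
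\end{proof}

\subsection{Integration along semicircles}

\begin{proof}[Proof of Proposition~\ref{prop:Mass}]
For small $r$ and $\omega\in S^{n-1}$ consider the curve
$$ c(s)=(x,y)=\tfrac r2\big(\operatorname{sech}s,\,(1+\tanh s)\omega\big),\qquad s\in\RR, $$
from $p$ to $r\omega$. Along it $|c'|_g^2=1+(h_x(\omega,\omega)-1)\operatorname{sech}^2s$, and $v_0=x/(x^2+|y|^2)$ equals $e^{-s}/r$. Therefore
\begin{equation}\label{eq:Path}
 \frac{d}{ds}\log\frac v{v_0}\geq1-\sqrt{1-W}\,|c'|_g\geq\tfrac12W|c'|_g-\tfrac12\big(|c'|_g^2-1\big).
\end{equation}
On the half space, $v_0^\sigma$ is the Poisson transform of $|y|^{-2\sigma}$. So Fact~\ref{fct:Scattering} and Fatou's lemma give $\liminf v/v_0\geq1$ as $s\to-\infty$. As $s\to+\infty$ we have $(v/v_0)^\sigma\to r^{2\sigma}G(p,r\omega)$. By \eqref{eq:Path} and Lemma~\ref{lem:Gradient}, $v\asymp1/r$ for $|s|\leq1$. There $W\gtrsim r^{2\sigma}$ by Lemma~\ref{lem:Hopf}.

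By hypothesis, a polynomial of weight at most $2\sigma$ in the $k_j$ reduces to its linear part. By \eqref{eq:NoInvariants}, the mean over $\omega$ of $h_x(\omega,\omega)-1$ at $c(s)$ is therefore $O(r^{2a})$. For the same reason the mean of $r^{2\sigma}G(p,r\omega)$ is $1+Ar^{2\sigma}+O(r^{2a})$. Integrate \eqref{eq:Path}, average over $\omega$ and use Jensen's inequality. This gives
$$ \log\big(1+Ar^{2\sigma}+O(r^{2a})\big)\geq c_0r^{2\sigma}-O(r^{2a}) $$
with $c_0>0$. Hence $A>0$.
\end{proof}

\section{The second variation and the conformal group}\label{sec:Variation}

In this section we prove Theorem~\ref{thm:B} and relate $F$ to the expansion \eqref{eq:Expansion}.

\subsection{The quadratic form}

The positive locally bounded solutions of $V=KV^q$ on $\RR^n$ are the \emph{bubbles}, that is, the translates and dilates of $U=U(0)\jy^{-2\sigma}$, where $\jy^2=1+|y|^2$ \cite{CLO06,Li04}. Put
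$$ \calH=L^2(\RR^n,U^{q-1}dy),\qquad Lw=qK(U^{q-1}w). $$
Under stereographic projection, $L$ acts on spherical harmonics of degree $\ell$ by $q(\sigma)_\ell/(n-\sigma)_\ell$. So $L$ is compact and self-adjoint on $\calH$, and $\ker(1-L)$ is the tangent space to the bubbles at $U$. We let $(1-L)^{-1}$ vanish on this kernel. Splitting the integral at $|y'|=2\jy$ shows that
\begin{equation}\label{eq:Integral}
 \int\varrho^jK\,U(y')^q\,dy'\lesssim\jy^{j-2\sigma}\qquad(0\leq j<n).
\end{equation}
The right hand side is integrable against $U^q$, and it lies in $\calH$ if $j<\frac n2$.

From now on let $n\geq5$ whenever $F$ is used. Let $k$ be a smooth trace-free symmetric endomorphism field on $S^n$. For small $t$ the metrics $h_t=\exp(tk)$ bound Poincar\'e--Einstein metrics $g_t$ on the ball which depend smoothly on $t$ \cite{GL91}. We only use the Taylor polynomial of $g_t$ of order two in $t$. Its coefficients solve linear equations on $\HH^{n+1}$ and are polyhomogeneous, so Section~\ref{sec:Green} applies modulo $t^3$. In stereographic coordinates write the Green function as $G_t=K+tG'+t^2G''+\cdots$. Then
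\begin{equation}\label{eq:FirstVariation}
 \langle G'V^q,V^q\rangle=0\qquad\text{for every bubble }V,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\RR^n)$. Indeed, the left hand side is a linear functional of $k$ which is invariant under a conjugate of ${\rm O}(n+1)$, and the sphere carries no invariant trace-free symmetric $2$-tensor. Differentiating in $V$ shows that $G'U^q\perp\ker(1-L)$. We define
\begin{equation}\label{eq:DefF}
 F(k)=\langle G''U^q,U^q\rangle+q\big(G'U^q,(1-L)^{-1}G'U^q\big)_\calH.
\end{equation}

If $f_0=U$ and $f_t=G_tf_t^q+O(t^2)$, then $\frac12F(k)$ is the coefficient of $t^2$ in
$$ \tfrac12\langle G_tf_t^q,f_t^q\rangle-\tfrac q{q+1}\int f_t^{q+1}. $$
This description is invariant under diffeomorphisms and conformal changes. By \eqref{eq:FirstVariation} it does not see terms of order $t^2$ in $h_t$. Hence $F(k)$ depends only on the transverse trace-free part of $k$. That part is a sum $\sum_{\ell\geq2}k^{(\ell)}$, where $k^{(\ell)}$ belongs to the irreducible representation of ${\rm O}(n+1)$ with highest weight $(\ell,2)$.

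\subsection{The eigenvalues}

It is convenient to write beta and gamma integrals as expectations. The symbols $\sG_\alpha$ and $\sB_{\alpha,\beta}$ denote independent gamma and beta variables, so that
$$ \EE\,\sG_\alpha^s=\frac{\Gamma(\alpha+s)}{\Gamma(\alpha)},\qquad \EE\,\sB_{\alpha,\beta}^s=\frac{\Gamma(\alpha+s)\Gamma(\alpha+\beta)}{\Gamma(\alpha)\Gamma(\alpha+\beta+s)}. $$

\begin{proposition}\label{prop:Eigenvalues}
There are $c>0$ and an independent positive random variable $\sZ$ with $\EE\sZ\leq(n-2)\kappa$ such that
\begin{equation}\label{eq:Eigenvalues}
 F(k)=c\sum_{\ell\geq2}\ell(\ell+n-1)\,\Theta_\ell\,\|k^{(\ell)}\|_{L^2}^2,\qquad
 \Theta_\ell=\EE\Big(1+\frac{\sZ\,\sG_\ell}{\sB_{n-1,\ell+1}}\Big)^{-1}.
\end{equation}
Moreover $\Theta_\ell\asymp\ell^{2\gamma-2}$.
\end{proposition}

\begin{proof}
Let $k$ be transverse and trace-free, and put $S=\sinh^2r$. In geodesic polar coordinates $g_t=dr^2+S\,h_{t,r}$, and $2e^{-r}$ is the defining function belonging to $h_{t,\infty}$. By the linearized Einstein equation, the term of first order in $h_{t,r}$ is $\sum_\ell\psi_\ell(r)k^{(\ell)}$. Here $\psi_\ell$ is the regular solution of
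$$ \psi''+n\coth r\,\psi'=\ell(\ell+n-1)\psi/S,\qquad\psi(\infty)=1. $$
For $\vartheta=\partial_r\log\sqrt{\det h_{t,r}}$, the equation $\Ric(\partial_r,\partial_r)=-n$ reads
\begin{equation}\label{eq:Riccati}
 (S\vartheta)'=-\tfrac14S\,|\partial_rh_{t,r}|^2.
\end{equation}
In particular $\vartheta=O(t^2)$.

For $t=0$ the Poisson transform of $1$ is
$$ \varphi=\frac{2^{1-n+\sigma}\sqrt\pi\,\Gamma(n-\sigma)}{\Gamma(\frac{n+1}2)\Gamma(\gamma)}\,{}_2F_1\big(\tfrac\sigma2,\tfrac{n-\sigma}2;\tfrac{n+1}2;-S\big), $$
and $P1=q_0:=\Gamma(n-\sigma)/\Gamma(\sigma)$. For general $t$ we have $(\Delta+\lambda)\varphi=\vartheta\varphi'$, so $P1=q_0+O(t^2)$. We may therefore take $f_t$ constant on the sphere. Then $F(k)$ is a negative multiple of the coefficient of $t^2$ in ${\rm vol}^{-2\sigma/n}\int P1$. Modulo $t^3$, Green's formula and the definition of $\vartheta$ give
$$ \int(P1-q_0)=\frac{d_\gamma}{2\gamma}\iint\vartheta\,\varphi\varphi'S^{n/2}\,dr\,d\omega,\qquad {\rm vol}=|S^n|+\iint\vartheta\,dr\,d\omega. $$
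Insert \eqref{eq:Riccati} and put $C=-4\gamma^2q_0/(nd_\gamma)>0$. Up to a positive constant, the coefficient of $\|k^{(\ell)}\|^2$ in $F$ is
\begin{equation}\label{eq:Coefficient}
 \int_0^\infty\psi_\ell'(r)^2\,S(r)\int_r^\infty\frac{C-\varphi\varphi'S^{n/2}}{S}\,dr'\,dr.
\end{equation}

Both $\varphi$ and $\psi_\ell={\rm const}\cdot S^{\ell/2}{}_2F_1(\frac\ell2,\frac{\ell+n}2;\ell+\frac{n+1}2;-S)$ can be squared by Clausen's formula
$$ {}_2F_1(\alpha,\beta;\alpha+\beta+\tfrac12;z)^2={}_3F_2(2\alpha,2\beta,\alpha+\beta;2\alpha+2\beta,\alpha+\beta+\tfrac12;z). $$
The Mellin transform of ${}_3F_2((\alpha_i);(\beta_i);-S)$ is $\Gamma(s)\prod_i\frac{\Gamma(\alpha_i-s)}{\Gamma(\alpha_i)}\prod_i\frac{\Gamma(\beta_i)}{\Gamma(\beta_i-s)}$. We also have $d(S\psi_\ell'^2)=\ell(\ell+n-1)\,d(\psi_\ell^2)-(n-1)\psi_\ell'^2\,dS$. Comparing moments gives the following two statements about the variable $w=1/S$.
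\begin{enumerate}
\item[(i)] The measure $-\varphi\varphi'S^{n/2-1}dr$ has total mass $C$. After normalization, $w$ has the law of $\sG_1\sB_{1-\gamma,\frac12+\gamma}\sB_{1+\gamma,\sigma}/\sG_{n/2}$, whose mean is $\frac{8(1-\gamma^2)}{3(n^2-4)}$.
\item[(ii)] The measure $\psi_\ell'^2\,dS$ has total mass $\frac{\ell(\ell+n-1)}{n-1}$. After normalization, $w$ has the law of $\sG_1\sB_{n-1,\ell+1}\sB_{\frac n2,\frac12}/\sG_\ell$.
\end{enumerate}
Let $\Pi(w)$ be the probability that the variable in (i) exceeds $w$. The inner integral in \eqref{eq:Coefficient} equals $C(\coth r-\Pi(w))$. So \eqref{eq:Coefficient} equals
$$ \frac C2\int\big(1-(1+w)^{-1/2}\Pi(w)\big)\,\psi_\ell'^2\,dS. $$
The factor $\sG_1$ in (i) makes $\Pi$ completely monotone. By Bernstein's theorem $(1+w)^{-1/2}\Pi(w)=\EE e^{-w/\sZ_0}$ for a positive variable $\sZ_0$, and $\EE\sZ_0\leq\int\Pi\,dw\leq\frac8{3(n^2-4)}$. Integrating out $\sG_1$ in (ii) gives \eqref{eq:Eigenvalues} with $\sZ=\sZ_0/\sB_{\frac n2,\frac12}$.

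Finally, $1-(1+w)^{-1/2}\Pi(w)\asymp\min\{1,w^{1-\gamma}\}$. Under (ii), $\ell^2w$ has bounded mean and converges in law to a positive variable. Hence $\Theta_\ell\asymp\ell^{2\gamma-2}$.
\end{proof}

Put $b_\ell=\Theta_\ell\,\ell!/(\ell+n-2)!\asymp\ell^{-2\sigma}$, and define $\rho_\ell$ by
$$ b_\ell-b_{\ell+1}=(n-2)\rho_\ell\,\frac{\ell!}{(\ell+n-1)!}. $$
Let $N_\ell=\ell(\ell+n)$ and $\xi_\ell=\sZ\,\sG_\ell/\sB_{n-1,\ell+2}$. Then $\EE\xi_\ell=\kappa_0N_\ell$ with a constant $\kappa_0\leq\kappa$. The $s$-th moments of the variables in $\Theta_\ell$ and $\Theta_{\ell+1}$ are those of $\xi_\ell$ multiplied by $1-\frac s{\ell+n}$ and $1+\frac s\ell$ respectively. Multiplication by $s$ corresponds to applying $\xi\partial_\xi$ to the integrand. We obtain
\begin{equation}\label{eq:rho}
 \rho_\ell=\EE\,\phi_\ell(\xi_\ell),\qquad \phi_\ell(\xi)=\frac1{1+\xi}+\frac{\theta_\ell\,\xi}{(1+\xi)^2},\qquad\theta_\ell=\frac{2+n/N_\ell}{n-2}\leq1.
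\end{equation}
Since $(1+\xi)^{-1}\leq\phi_\ell\leq1$, Jensen's inequality gives \eqref{eq:rhoBounds}.

\subsection{Polynomial perturbations}

Let $K'[k]$ and $K''[k]$ be the parts of $\sum_mK_m$ that are linear and quadratic in $k=\sum_jk_j$. A polynomial field of degree less than $n$ is integrable on $S^n$, so its components $k^{(\ell)}$ are defined.

\begin{lemma}\label{lem:Polynomial}
\begin{enumerate}
\item For $k\in V_j$ with $j\leq2\sigma$ and every bubble $V$ we have $\langle K'[k]V^q,V^q\rangle=0$.
\item For $k\in V_{<\sigma}$ define $F(k)$ by \eqref{eq:DefF}, with $K'[k]$ and $K''[k]$ in place of $G'$ and $G''$. Then \eqref{eq:Eigenvalues} holds.
\item If $\sigma\in\NN$, $k\in V_\sigma$ and the series in \eqref{eq:Eigenvalues} diverges, then $\Lambda(k)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a radial cutoff equal to $1$ near $0$, and let $G'_R$, $G''_R$ belong to $k_R=\chi(\cdot/R)k$. The field $k_R$ is a dilate of $\chi\sum_jR^jk_j$. The kernels belonging to the fixed fields $\chi k_j$ are $O(K)$ on $\RR^n\times\RR^n$, and near the origin they are described by the $t$-derivatives of \eqref{eq:Expansion}. We scale back.

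For $k\in V_j$, the constants $A$ and $\Lambda$ do not contribute to $G'_R$, by \eqref{eq:NoInvariants}. So $G'_R\to K'[k]$ pointwise as $R\to\infty$, and $|G_R'|\lesssim\varrho^jK$. Now (1) follows from \eqref{eq:FirstVariation} and \eqref{eq:Integral}. If $j\leq\sigma$, we also get $G'_RU^q\to K'[k]U^q$ in $\calH$.

The part of $G''_R-K''[k]$ which is bilinear in $k_j$ and $k_{j'}$, $j+j'<2\sigma$, is
$$ O\big(R^{j+j'-2\sigma}(1+\varrho^{2a}K)\big). $$
So $F(k_R)\to F(k)$ in (2). On the other hand $k_R\to k$ in $H^\gamma(S^n)$, because $k$ has a conormal singularity of order less than $\frac n2-\gamma$ at one point. The series \eqref{eq:Eigenvalues} is continuous on $H^\gamma$, and (2) follows.

In (3) the same scaling gives $F(k_R)=\Lambda(k)(\int U^q)^2\log R+O(1)$, while $F(k_R)\to\infty$ by Fatou's lemma.
\end{proof}

Let a dot denote multiplication of the terms of weight $m$ by $m$. For $k\in V_{<\sigma}$ we get
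\begin{equation}\label{eq:QFormula}
 \calQ(k)=\langle\dot K''[k]U^q,U^q\rangle+2q\big(\dot K'[k]U^q,(1-L)^{-1}K'[k]U^q\big)_\calH.
\end{equation}

\subsection{The action of the dilations}

Conformal vector fields act by Lie derivative on trace-free symmetric endomorphism fields, modulo the image of the conformal Killing operator. This representation is unitary for the norm $\sum_\ell\frac{\Gamma(\ell+n)}{\Gamma(\ell)}\|k^{(\ell)}\|^2$ (cf.\ \cite{MO14}). To see this, let $\omega$ be a first spherical harmonic. Its gradient acts by $\nabla_{\nabla\omega}=\frac12(n\omega-[\nabla^*\nabla,\omega])$. This operator equals $-\ell\omega$ from degree $\ell$ to degree $\ell+1$, and $(\ell+n)\omega$ in the opposite direction.

The restriction of $(\ell,2)$ to ${\rm O}(n)$ contains each $(m,e)$ with $2\leq m\leq\ell$ and $e\leq2$ once. Fix a vector in the type $(m,e)$. The corresponding fields are described by sequences $(c_\ell)_{\ell\geq m}$ of orthonormal coordinates, and $F$ is a positive multiple of $\sum_\ell b_\ell c_\ell^2$. By the Gelfand--Tsetlin formulas for the Lorentz group \cite{Hir62}, the Euler field $D=y\partial_y$ acts, for a suitable choice of signs, by
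$$ (Dc)_\ell=t_\ell c_{\ell+1}-t_{\ell-1}c_{\ell-1},\qquad
 t_\ell^2=\frac{(\ell-m+1)(\ell+n+m-1)(\ell-e+2)(\ell+n+e-2)}{(2\ell+n-1)(2\ell+n+1)}. $$

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $z=\ell+\frac{n-1}2$ and
$$ c_\ell=\sqrt{w_\ell}\,Y(z),\qquad w_\ell=z\prod_{i=e-1}^{m-1}(\ell-i)(\ell+n-1+i). $$
Then $2t_\ell\sqrt{w_\ell w_{\ell+1}}=\prod_{i=e-2}^{m-1}(\ell-i)(\ell+n+i)$, and
$$ DY(z)=\frac{(\ell-e+2)(\ell+n+m-1)\,Y(z+1)-(\ell+n+e-3)(\ell-m)\,Y(z-1)}{2z}. $$
This operator is triangular on even polynomials, with eigenvalue $m+2-e+2i$ in degree $2i$.

An element of $V_j$ is determined by its linearized Weyl tensor (see \cite{Bre07}; this is the linearized uniqueness of conformal normal coordinates). This has two consequences. First, $V_j$ injects into the space of sequences. Second, $V_j$ embeds into ${\rm Sym}^{j-2}\RR^n\otimes(2,2)$, so it contains $(m,e)$ only if $j=m+2-e+2i$ with $i\geq0$.

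The sequence of an element of $V_j$ solves the recurrence $Dc=jc$, whose solutions form a line. It is therefore given by an even polynomial $Y$ of degree $2i$, and $b_\ell c_\ell^2\asymp\ell^{2j-2\sigma-1}$. For $j<\sigma$ we may sum by parts:
$$ 2\sum_\ell b_\ell c_\ell(Dc)_\ell=2\sum_\ell(b_\ell-b_{\ell+1})\,t_\ell c_\ell c_{\ell+1}. $$
Up to positive constants, the left hand side is $\calQ$ and the right hand side is \eqref{eq:Series}.
\end{proof}

For $j=\sigma$ the series $\sum b_\ell c_\ell^2$ diverges. So Lemma~\ref{lem:Polynomial}~(3) gives:
\begin{equation}\label{eq:Log}
 \text{if $\sigma\in\NN$, then $\Lambda$ is positive definite on $V_\sigma$.}
\end{equation}

\section{Positivity of the Pohozaev form}\label{sec:Positivity}

In this section we prove Theorem~\ref{thm:C}. For $n\leq8$ only constant $Y$ occur and there is nothing to prove. So let $9\leq n\leq23$. Then $\deg Y\leq8$.

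\subsection{Ratios of consecutive weights}

\begin{lemma}\label{lem:Ratio}
For $(m,e)=(2,2)$ we have $\displaystyle\frac{\Omega_{\ell+1}}{\Omega_\ell}\geq\frac{\ell+6}{\ell+n+5}$ for all $\ell\geq2$.
\end{lemma}

\begin{proof}
By definition,
$$ \frac{\Omega_{\ell+1}}{\Omega_\ell}=\frac{(\ell+1)^2(\ell+n+2)}{(\ell-1)(\ell+n)^2}\cdot\frac{\rho_{\ell+1}}{\rho_\ell}. $$
We bound the last factor in two ways.

\emph{Large $\ell$.} Condition on $\sZ$. Weighting the law of $\xi_\ell$ by $1/\xi_\ell$ gives the law of $\sZ\sG_{\ell-1}/\sB_{n,\ell+2}$, which increases stochastically with $\ell$. The function $\xi\phi_\ell(\xi)$ is increasing, and $\phi_{\ell+1}/\phi_\ell\geq(1+\theta_{\ell+1})/(1+\theta_\ell)$. Hence
$$ \frac{\rho_{\ell+1}}{\rho_\ell}\geq\frac{(\ell-1)(\ell+n+1)}{\ell(\ell+n+2)}\cdot\frac{1+1/N_{\ell+1}}{1+1/N_\ell}, $$
where the first factor is the ratio of the conditional means of $1/\xi_{\ell+1}$ and $1/\xi_\ell$. Consequently
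$$ \frac{\Omega_{\ell+1}}{\Omega_\ell}\geq\frac{\ell+1}{\ell+n}\cdot\frac{N_{\ell+1}+1}{N_\ell+1}\geq\frac{\ell+1}{\ell+n}\cdot\frac{N_{\ell+1}+n-1}{N_\ell+n-1}=\frac{\ell+2}{\ell+n-1}. $$
This proves the claim for $\ell\geq2n-8$.

\emph{Small $\ell$.} Realize $\xi_{\ell+1}$ as $\xi_\ell\,(1+\sG_1/\sG_\ell)/\sB_{\ell+n+1,1}$. Since $\theta_{\ell+1}\leq\frac13$, the function $\phi_{\ell+1}$ is convex and $-\phi_{\ell+1}'(\xi)\leq(1-\theta_{\ell+1})/(1+\xi)$. Thus
$$ \phi_\ell(\xi_\ell)-\phi_{\ell+1}(\xi_{\ell+1})\leq\frac1{1+\xi_\ell}\Big[(1-\theta_{\ell+1})(\xi_{\ell+1}-\xi_\ell)+(\theta_\ell-\theta_{\ell+1})\xi_\ell\Big]. $$
Both $\xi_\ell$ and the bracket increase with $\sZ$, with the gamma variables and with the inverses of the beta variables. By the Chebyshev--Harris inequality the two factors on the right are negatively correlated. The first has mean at most $\rho_\ell$. The bracket has mean $\kappa_0\frac{n-4}{n-2}(2\ell+n+1)$, and $\kappa\frac{n-4}{n-2}\leq3/n^3$ for $n\geq9$. So it suffices that
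$$ \frac{(\ell+1)^2(\ell+n+2)(\ell+n+5)}{(\ell-1)(\ell+6)(\ell+n)^2}\Big(1-\frac{3(2\ell+n+1)}{n^3}\Big)\geq1 $$
for the finitely many pairs with $9\leq n\leq23$ and $2\leq\ell\leq2n-9$. The left hand side exceeds $1.01$ for all of them. It is closest to $1$ for $n=23$ and $\ell=7,8$.
\end{proof}

\subsection{Comparison with model weights}

Let $\omega_\ell>0$, and let $y_\ell>0$ be increasing. We call $(\omega_\ell,y_\ell)_{\ell\geq2}$ \emph{good} if
$$ \sum_{\ell\geq\ell_0}\omega_\ell\,\pi(y_\ell)\pi(y_{\ell+1})>0 $$
for every $\ell_0\geq2$ and every real polynomial $\pi\neq0$ of degree at most $4$ for which the series converges.

\begin{lemma}\label{lem:Comparison}
Suppose that $(\tilde\omega_\ell,(\ell+\tilde c)^2)$ is good, that $\omega_\ell/\tilde\omega_\ell$ is nondecreasing, and that $0\leq c\leq\tilde c$. Then $(\omega_\ell,(\ell+c)^2)$ is good.
\end{lemma}

\begin{proof}
The variable $y=(\ell+c)^2$ is a convex increasing function of $\tilde y=(\ell+\tilde c)^2$. We claim that every real irreducible factor of $\pi(y)$ is a polynomial in $\tilde y$ of no larger degree times a positive nondecreasing function.

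A monic factor whose roots have nonpositive real part is itself positive and increasing. For $y_0>0$ we have $y-y_0=(\tilde y-\tilde y_0)\,\delta(\tilde y)$ with a positive nondecreasing difference quotient $\delta$. For a quadratic factor put $\delta_0=\delta(\tilde y_0)$. Then
$$ \frac{(y-y_0)^2+\delta_0^2b^2}{(\tilde y-\tilde y_0)^2+b^2}=\delta_0^2+(\delta^2-\delta_0^2)\frac{(\tilde y-\tilde y_0)^2}{(\tilde y-\tilde y_0)^2+b^2} $$
is nondecreasing on both sides of $\tilde y_0$. This proves the claim.

Our series thus arises from a series for $(\tilde\omega,\tilde y)$ by inserting positive nondecreasing factors. By Abel summation it is a nontrivial nonnegative combination of the tails of that series.
\end{proof}

The next lemma is proved in Appendix~\ref{sec:Wilson}.

\begin{lemma}\label{lem:Models}
\begin{enumerate}
\item The following two pairs are good:
$$ \Big(\frac{\Gamma(\ell+6)}{\Gamma(\ell+25)},\ (\ell+\tfrac{29}2)^2\Big),\qquad\Big(\frac{\Gamma(\ell+\frac{15}2)}{\Gamma(\ell+\frac{55}2)},\ (\ell+\tfrac{33}2)^2\Big). $$
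\item For $n\in\{21,22,23\}$ and $(m,e)=(2,2)$, the bounds \eqref{eq:rhoBounds} imply that \eqref{eq:Series} is positive for all even $Y\neq0$ of degree at most $8$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $(m,e)=(2,2)$. For $n\leq20$, Lemmas~\ref{lem:Ratio} and \ref{lem:Comparison} reduce the claim to the first model. For $n\geq21$ it is Lemma~\ref{lem:Models}~(2).

For any other type, $\Omega_\ell$ contains at least one further factor $(\ell-i)(\ell+n+i)$ with $i\geq-1$. All these factors increase with $\ell$, and the one with $i=-1$ has the smallest ratios. Hence for $\ell\geq m$
$$ \frac{\Omega_{\ell+1}}{\Omega_\ell}\geq\frac{(\ell+6)(\ell+2)(\ell+23)}{(\ell+28)(\ell+1)(\ell+22)}\geq\frac{\ell+\frac{15}2}{\ell+\frac{55}2}. $$
The last inequality reduces to $55\ell+2970\geq0$. Now apply Lemma~\ref{lem:Comparison} on $\ell\geq m$ with the second model.
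\end{proof}

\section{Blow-up analysis}\label{sec:Blowup}

In this section we prove Theorem~\ref{thm:A}. After multiplying $f$ by a constant, \eqref{eq:Yamabe} reads $f=Gf^q$. It suffices to bound $\max f$. Indeed, the equation then gives a H\"older bound and $\max f\gtrsim1$. Hence $\int f^q\gtrsim1$ and $\min f\gtrsim1$, and elliptic regularity gives bounds on all derivatives.

\subsection{The highest bubble}

Suppose that $\max f_i=f_i(p_i)\to\infty$. We use metrics which are normal at $p_i$. Along a subsequence they converge smoothly to a metric which is normal at a point $p$, and the constants $A$ converge by Lemma~\ref{lem:Expansion}. Define $\varepsilon\to0$ by $f_i(p_i)=U(0)\varepsilon^{-\sigma}$. Multiply the metric by $\varepsilon^{-2}$, rescale $f_i$, $G$ and the coordinates accordingly, and drop the index $i$.

Then $f$ is uniformly bounded and $f=\int G\,d\mu$ with $d\mu=f^q\,d{\rm vol}$. The bounds \eqref{eq:GBounds} persist. The expansion \eqref{eq:Expansion} holds on a ball of radius comparable to $1/\varepsilon$, with the replacements
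$$ k_j\to\varepsilon^jk_j,\qquad A\to\varepsilon^{2\sigma}A,\qquad\log|y-y'|\to\log(\varepsilon|y-y'|),\qquad\varrho^{2a}\to(\varepsilon\varrho)^{2a}. $$

By \eqref{eq:GBounds} the functions $f$ are locally equicontinuous. A subsequence converges locally uniformly to a solution of $f_\infty=Kf_\infty^q+b$, where
$$ b=\lim_{s\to\infty}\lim_{i\to\infty}\int_{M\setminus B_s}G(0,\cdot)\,d\mu. $$
Since $f_\infty\geq b$ and $Kf^q_\infty$ is finite, $b=0$. So $f_\infty$ is a bubble with maximum $U(0)$ at the origin, that is, $f_\infty=U$.

We measure the influence of the rest of the solution by
$$ t(s)=s^{2\sigma}\int_{M\setminus B_s}G(0,\cdot)\,d\mu. $$
As $b=0$, we have $\lim_it(s)=O(s^{-2\gamma})$. Note also that $\mu(B_{8s}\setminus B_s)\lesssim t(s)$. By \eqref{eq:GBounds} we can fix $H\geq8$ such that
\begin{equation}\label{eq:InOut}
 (y\partial_y+\sigma)G(y,y')\gtrsim G(0,y')\qquad\text{for }y\in B_s,\ y'\notin B_{Hs}.
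\end{equation}
Below, $r_0$ denotes a small positive constant.

\begin{lemma}\label{lem:Decay}
There is $\eta>0$ with the following property. If $R\geq1$, $R\leq s\leq r_0/\varepsilon$ and $t\leq\eta$ on $[R,s]$, then $f\leq C(R)\jy^{-2\sigma}$ on $B_{Hs}$.
\end{lemma}

\begin{proof}
Let $4R\leq r=|y_0|\leq Hs$. Since $s^{-2\sigma}t(s)$ decreases, $t(r/4)\leq H^{2\sigma}\eta$. Let $m(\tau)$ be the supremum of $f$ on $B_\tau(y_0)$. For $\tau<\tau'\leq r/2$, splitting the integral $f=\int G\,d\mu$ gives
$$ m(\tau)\lesssim m(\tau')^{2\sigma q/n}\mu\big(B_{r/2}(y_0)\big)^{2\gamma/n}+(\tau'-\tau)^{-2\sigma}\mu(B_{4r})+r^{-2\sigma}t(r/4). $$
Here $2\sigma q/n>1$ and $f$ is bounded. So for small $\eta$ the first term contributes at most $\frac12m(\tau')$. The standard iteration yields $f(y_0)\lesssim r^{-2\sigma}(1+\mu(B_{4r}))$.

Summing over dyadic annuli gives $\mu(B_{4r})\lesssim\log r$. Thus $f\lesssim\jy^{-2\sigma}\log(1+\jy)$ on $B_{Hs}$. Since $2\sigma q>n$, this improves the bound to $\mu(B_{4r})\lesssim1$, and the claim follows.
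\end{proof}

Fix $R$ such that $\lim_it(s)<\eta/2$ for all $s\geq R$, and put $k=\sum_{2\leq j\leq\sigma}\varepsilon^jk_j$.

\subsection{The Pohozaev inequality}

\begin{proposition}\label{prop:Pohozaev}
Under the hypotheses of Theorem~\ref{thm:A} there are $R'\geq R$ and $c,C>0$ such that the following holds for large $i$. If $R'\leq s\leq r_0/\varepsilon$ and $t\leq\eta$ on $[R,s]$, then
\begin{equation}\label{eq:Pohozaev}
 c\,s^{-2\sigma}t(s)+c\,|k|^2+2\sigma\mu(B_s)^2\varepsilon^{2\sigma}A\leq Cs^{-2a}.
\end{equation}
If $\sigma\in\NN$, the term $c|\log\varepsilon|\,\varepsilon^{2\sigma}|k_\sigma|^2$ may be added on the left.
\end{proposition}

\begin{proof}
The symbol $o(\cdot)$ refers to the limit in which $s$ and $i$ both tend to infinity. We use Lemma~\ref{lem:Decay} and \eqref{eq:Integral} throughout.

\emph{Step 1: the identity.} Let $Z=\chi(y/s)\,y\partial_y$, where $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. Put $\mathcal D=Z+\frac\sigma n\operatorname{div}Z$. Then $\int f^q\mathcal Df=0$, and hence
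$$ \iint(\mathcal D_y+\mathcal D_{y'})G\,d\mu\,d\mu=0. $$
The integrand is $O(G)$ by \eqref{eq:GBounds}. The diagonal causes no extra term, because $Z_y+Z_{y'}$ is tangent to it.

Pairs with a point in $B_{Hs}\setminus B_s$ contribute $O(\int_{B_{Hs}\setminus B_s}f^{q+1})=O(s^{-n})$. Pairs with both points outside $B_{Hs}$ contribute nothing. Applying \eqref{eq:InOut} to the mixed pairs we get
\begin{equation}\label{eq:Step1}
 c\,s^{-2\sigma}t(s)+I\lesssim s^{-n},\qquad I=\iint_{B_s\times B_s}(y\partial_y+y'\partial_{y'}+2\sigma)G\,d\mu\,d\mu.
\end{equation}

\emph{Step 2: linearization.} Let $f_s=f1_{B_s}$, and let $V$ be a bubble near $U$ which minimizes the norm of $w=f_s-V$ in $\calH$. Since $f_s\to U$ in $\calH$, we have $V\to U$, and the projection of $w$ onto $\ker(1-L)$ is $o(\|w\|)$. Write $f_s^q-V^q=\beta w$. Then $0\leq\beta\lesssim U^{q-1}$ and $\beta\to qU^{q-1}$ pointwise. As $L$ is compact,
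$$ (1-L)w=f_s-Kf_s^q+o(\|w\|). $$

We evaluate the right hand side with \eqref{eq:Expansion}. The terms of weight greater than $\sigma$, the logarithm, the constant and the remainder are all $O((\varepsilon\varrho)^aK)$. So they contribute $O(s^{-a}\jy^{a-2\sigma})$. The same bound holds for $\int_{M\setminus B_s}G\,d\mu$ on $B_s$, and for $Kf_s^q$ outside $B_s$. Since $a<\frac n2$, we conclude that in $\calH$
\begin{equation}\label{eq:Step2}
 w=(1-L)^{-1}K'[k]U^q+o(|k|)+O(s^{-a}).
\end{equation}

\emph{Step 3: the inner integral.} The operator in $I$ annihilates $K$ and multiplies $K_m$ by $m$. We go through the terms of \eqref{eq:Expansion}.

By Lemma~\ref{lem:Polynomial}~(1), the terms linear in $k$ give
$$ \big\langle\dot K'[k](f_s^q+V^q),\beta w\big\rangle=2q\big(\dot K'[k]U^q,w\big)_\calH+o(|k|\,\|w\|). $$
By the same lemma, a term linear in $\varepsilon^jk_j$ with $\sigma<j\leq2\sigma$ is bounded by a multiple of
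$$ \int\varepsilon^j\jy^{j-2\sigma}\,|f_s^q-V^q|\,dy\lesssim s^{-a}\|w\|+s^{-n}. $$
Here we used $(\varepsilon\jy)^j\lesssim(\jy/s)^a$ on $B_s$. The terms quadratic in $k$ give $\langle\dot K''[k]U^q,U^q\rangle+o(|k|^2)$.

Every other monomial of weight at most $2\sigma$ either has three factors from $k$, or has a factor from $k$ and a factor of weight greater than $a$. Even with a logarithm these give $o(|k|^2)+O(|k|s^{-a})$. The constant gives $2\sigma\mu(B_s)^2\varepsilon^{2\sigma}A$, and the remainder gives $O(\varepsilon^{2a})$.

If $\sigma\notin\NN$, then \eqref{eq:QFormula} and \eqref{eq:Step2} now show that
\begin{equation}\label{eq:Step3}
 I=\calQ(k)+2\sigma\mu(B_s)^2\varepsilon^{2\sigma}A+o(|k|^2)+O(|k|s^{-a}+s^{-2a}).
\end{equation}
If $\sigma\in\NN$, the same holds with $\calQ(k)$ replaced by
\begin{equation}\label{eq:LogForm}
 \tilde\calQ(k)+2\sigma\mu(B_s)^2|\log\varepsilon|\,\varepsilon^{2\sigma}\Lambda(k_\sigma),
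\end{equation}
where $\tilde\calQ$ is a fixed quadratic form on $V_{<\sigma}\oplus V_\sigma$ which extends $\calQ$.

\emph{Step 4: the sign.} In case (1) of Theorem~\ref{thm:A} we have $\calQ(k)\gtrsim|k|^2$ by Theorem~\ref{thm:C}. If $\sigma\in\NN$, then by \eqref{eq:Log} the form \eqref{eq:LogForm} is at least a positive multiple of $|k|^2+|\log\varepsilon|\,\varepsilon^{2\sigma}|k_\sigma|^2$. In case (2) we have $k=0$.

In case (3) we may assume $n\geq24$. Then $|k_2|+|k_3|\gtrsim1$, so $k=\varepsilon^2k_2+\varepsilon^3k_3+o(|k|)$. On $V_2\oplus V_3$ the form $\calQ$ is positive definite, since only constant $Y$ occur there. This gives the same lower bound.

In all cases \eqref{eq:Pohozaev} follows from \eqref{eq:Step1}, \eqref{eq:Step3} and Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The constants $A$ are bounded. So under the hypothesis of Proposition~\ref{prop:Pohozaev},
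$$ t(s)\leq C\big(s^{2\sigma-2a}+(\varepsilon s)^{2\sigma}\big). $$
After increasing $R'$ and decreasing $r_0$, the right hand side is less than $\eta$ on $[R',r_0/\varepsilon]$. For large $i$ we have $t<\eta$ on $[R,R']$. By continuity, $t<\eta$ on all of $[R,r_0/\varepsilon]$.

We may therefore take $s=r_0/\varepsilon$ in \eqref{eq:Pohozaev}. Dividing by $\varepsilon^{2\sigma}$ gives
$$ |k_j|\lesssim\varepsilon^{\sigma-j}\quad(j<\sigma),\qquad|k_\sigma|^2\lesssim|\log\varepsilon|^{-1}\quad(\text{if }\sigma\in\NN),\qquad A\leq O(\varepsilon^{2a-2\sigma}). $$
At the limit point $p$ we thus have $k_j=0$ for all $j\leq\sigma$, and $A\leq0$. This contradicts Proposition~\ref{prop:Mass}.
\end{proof}

\appendix

\section{The computation with Wilson polynomials}\label{sec:Wilson}

In this appendix we prove Lemma~\ref{lem:Models}.

\subsection{A tridiagonal criterion}

Consider the weight
$$ \omega(t)=\prod_{i=1}^3\frac{\Gamma(t+a_i)}{\Gamma(t+1-a_i)},\qquad t=a_1,a_1+1,\dots, $$
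extended evenly to negative $t$. We assume $a_2,a_3<0$, $a_1+a_2\geq1$, $a_1+a_3\geq1$ and $T:=-(a_1+a_2+a_3)>6$. In this appendix $\langle\cdot,\cdot\rangle$ denotes half the weighted sum over both half lattices.

The monic orthogonal polynomials $p_k(t)$ form a finite Wilson system \cite{Wil80,Ner02}. Their squared norms $h_k$ are finite for $k<T+1$. We have $tp_k=p_{k+1}+u_kp_{k-1}$ and $h_k=u_kh_{k-1}$, where
\begin{align*}
 u_{2j-1}&=\frac{(T+2-j)(j-1+a_1)(j-1+a_2)(j-1+a_3)}{(T+3-2j)(T+2-2j)},\\
 u_{2j}&=\frac{j(j-1+a_1+a_2)(j-1+a_1+a_3)(1-j-a_2-a_3)}{(T+2-2j)(T+1-2j)},\\
 h_0&=\frac{\Gamma(a_1)\Gamma(a_1+a_2)\Gamma(a_1+a_3)\Gamma(T+1)}{2\,\Gamma(1-a_2)\Gamma(1-a_3)\Gamma(1-a_2-a_3)}.
\end{align*}

For $1\leq j\leq4$ there is an even polynomial $Y_j$ with
\begin{equation}\label{eq:Shift}
 Y_j(t+\tfrac12)=p_{2j}+j\,p_{2j-1}+\frac{j\,u_{2j-1}}{T+2-j}\,p_{2j-2}.
\end{equation}
To see this, put $b_i=a_i-\frac12$ and $w(z)=z\,\omega(z+\frac12)/\prod_i(z+b_i)$ for $z=b_1,b_1+1,\dots$. (The case $a_1+a_2=1$ follows by continuity.) For even $Y$ and any polynomial $\pi$, shifting the summation index gives $\langle Y(t+\frac12),\pi\rangle=\sum_zwY\pi^\sharp$, where
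$$ \pi^\sharp(z)=\frac1{2z}\Big[\pi(z-\tfrac12)\prod_i(z-b_i)+\pi(-z-\tfrac12)\prod_i(z+b_i)\Big]. $$
The polynomial $\pi^\sharp$ is even. Its leading term is $z^{2j}$ for $\pi=p_{2j-2}$, and $(T+2-j)z^{2j}$ for $\pi=p_{2j-1}$. Hence \eqref{eq:Shift} holds for the monic even orthogonal polynomial of degree $2j$ of the weight $w$.

For even $Y$ write $Y(t+\frac12)=Y_+(t)+Y_-(t)$ with $Y_+$ even and $Y_-$ odd. Then
$$ Y(t-\tfrac12)Y(t+\tfrac12)=Y_+^2-Y_-^2. $$
Let $\varpi=1+\varkappa(t^2-\frac{n^2}4)$ be positive on the lattice, where $\varkappa\geq0$. Starting from $\delta_0=\infty$, define
\begin{align*}
 \delta_j={}&\frac{u_{2j}}{j^2}+\frac{u_{2j+1}}{(T+1-j)^2}-1-\varkappa\Big(u_{2j}+u_{2j+1}-\frac{n^2}4\Big)\\
 &-\frac{u_{2j}u_{2j-1}}{\delta_{j-1}}\Big(\frac1{j(T+2-j)}-\varkappa\Big)^2\qquad(j=1,2,3),\\
 \delta_*={}&\frac1{16}-\frac{u_7}{\delta_3}\Big(\frac1{4(T-2)}-\varkappa\Big)^2.
\end{align*}

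\begin{lemma}\label{lem:Criterion}
Let $R_4$ be an even function which is orthogonal to $p_0,p_2,p_4,p_6$ and satisfies $\langle R_4,p_8\rangle=h_7$. Put $z_*=\langle R_4,\varpi R_4\rangle/h_7$. If $\delta_1,\delta_2,\delta_3>0$ and $\delta_*>z_*$, then
$$ \langle Y_-,Y_-\rangle<\langle Y_+,Y_+/\varpi\rangle $$
for every even $Y\neq0$ of degree at most $8$.
\end{lemma}

\begin{proof}
We may assume $Y_-\neq0$. Put $R_j=p_{2j}/u_{2j}$ for $j\leq3$, and choose $r_1,\dots,r_4$ such that
$$ Y_-=r_1p_1+\sum_{j=2}^4\Big(\frac{r_j}j+\frac{r_{j-1}}{(T+2-j)u_{2j-2}}\Big)p_{2j-1}. $$
For $R=\sum_jr_jR_j$, formula \eqref{eq:Shift} gives $\langle R,Y_+\rangle=\langle Y_-,Y_-\rangle$. The quadratic form $\langle Y_-,Y_-\rangle-\langle R,\varpi R\rangle$ is tridiagonal in the variables $r_j\sqrt{h_{2j-1}}$. Its pivots are $\delta_j/u_{2j}$ for $j\leq3$ and $\delta_*-z_*$, so it is positive definite. The claim follows from $\langle R,Y_+\rangle^2\leq\langle R,\varpi R\rangle\langle Y_+,Y_+/\varpi\rangle$.
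\end{proof}

\subsection{The two models}

Take $\varkappa=0$, $T>7$ and $R_4=p_8/u_8$. Put $\alpha_j=j^2/u_{2j}$, $\beta_j=u_{2j-1}/(T+2-j)^2$ and
\begin{equation}\label{eq:eta}
 \eta_0=0,\qquad\eta_j=\alpha_j+\alpha_j\beta_j\frac{\eta_{j-1}}{1-\eta_{j-1}}.
\end{equation}
Then $\delta_j=\beta_{j+1}+1/\eta_j-1$, and Lemma~\ref{lem:Criterion} applies if $\eta_1,\dots,\eta_4<1$.

The tails of the two models are the weights with $a_2=1-a_1$ and with $a_3=-9$, $a_1\geq17$, respectively $a_3=-\frac{19}2$, $a_1\geq19$. For these weights
$$ \alpha_j=\frac{(T+2-2j)(T+1-2j)}{(a_1-\frac12)^2-(a_3+j-\frac12)^2},\qquad
 \alpha_j\beta_j=\frac{T+1-2j}{T+3-2j}\cdot\frac{(a_1-\frac12)^2-(j-\frac12)^2}{(a_1-\frac12)^2-(a_3+j-\frac12)^2}. $$
Both decrease as $a_1$ grows. So it suffices to consider the smallest $a_1$, for which the rounded values are
$$ \begin{array}{c|cccc}(a_1,a_2,a_3)&\eta_1&\eta_2&\eta_3&\eta_4\\\hline
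 (17,-16,-9)&0.280&0.486&0.709&0.879\\
 (19,-18,-\frac{19}2)&0.244&0.418&0.577&0.642\end{array} $$
This proves Lemma~\ref{lem:Models}~(1).

\subsection{Dimensions 21, 22 and 23}

For $(m,e)=(2,2)$ we have $\Omega_\ell=\rho_\ell\,\omega(\ell+\frac n2)$ with
\begin{equation}\label{eq:Parameters}
 (a_1,a_2,a_3)=\big(\tfrac n2+2,\,1-\tfrac n2,\,1-\tfrac n2\big),\qquad T=\tfrac n2-4.
\end{equation}
Take $\varkappa=\kappa$. By \eqref{eq:rhoBounds} the series \eqref{eq:Series} is at least $\langle Y_+,Y_+/\varpi\rangle-\langle Y_-,Y_-\rangle$. It remains to choose $R_4$. A polynomial would give $z_*=\infty$, so we use a function of slower growth.

Let $s=(25-n)/4$. One prime refers to the parameters $(a_1,a_2,a_3-s)$, and two primes to $(a_1,a_2-s,a_3-s)$. Since $a_2=a_3$, we have $\omega'^2=\omega\,\omega''$. The function $R_4=h_7\,\omega'p_8'/(h_8'\,\omega)$ is admissible, and $z_*=z_1z_2$ with
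$$ z_1=\frac{h_7h_8''}{h_8'^2},\qquad z_2=\frac{\langle p_8',\varpi p_8'\rangle''}{h_8''}. $$
The number $z_1$ is given by the formulas for $h_0$ and $u_k$. To find $z_2$ we use the recurrences to expand
$$ \frac{p_8'}{\sqrt{h_8''}}=\sum_{j=0}^4\frac{(-1)^jc_j\,p''_{2j}}{\sqrt{h''_{2j}}},\qquad c_4=1,\quad c_5=0. $$
Then
$$ z_2=\Big(1-\frac{\kappa n^2}4\Big)\sum_{j=0}^4c_j^2+\kappa\sum_{j=0}^4\Big(c_j\sqrt{u''_{2j+1}}-c_{j+1}\sqrt{u''_{2j+2}}\Big)^2. $$
For example, $(c_3,c_2,c_1,c_0)\approx(0.4188,0.1827,0.0627,0.0141)$ when $n=23$. The rounded values are
$$ \begin{array}{c|ccc|c|cc|c}n&\delta_1&\delta_2&\delta_3&10^3\delta_*&10^4z_1&z_2&10^3z_*\\\hline
 21&9.795&19.333&196.660&1.58&2.507&4.612&1.16\\
 22&8.643&15.110&79.968&1.94&3.299&3.300&1.09\\
 23&7.721&12.258&45.753&1.71&5.046&2.809&1.42\end{array} $$
In each row $\delta_*>z_*$. This proves Lemma~\ref{lem:Models}~(2).

\subsection{Comparison with the classical problem}

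The following observation is not used above, but it provides a check on Theorem~\ref{thm:B}. As $\gamma\to1$ we have $\rho_\ell\to1$. The sign of \eqref{eq:Series} for $(m,e)=(2,2)$ is then decided by \eqref{eq:eta} with the parameters \eqref{eq:Parameters}.

Here $\eta_1=\frac{(n-8)(n-10)}{36(n-2)}$, which first exceeds $1$ at $n=52$. For $n=25$ we find $\eta_3\approx1.07$, while for $n=24$ the four values are $0.283$, $0.493$, $0.720$ and $0.921$. These are the dimensions found in \cite{Bre08}, \cite{BM09} and \cite{KMS09}, respectively.

\end{document}
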